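\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\HH}{\mathscr H}
\newcommand{\TT}{\mathbb T}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}

\title{A Littlewood-type inequality for Dirichlet polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Dirichlet polynomials with arbitrary coefficients of modulus one satisfy
\[
\lim_{T\to\infty}\frac1{2T}\int_{-T}^T\Big|\sum_{n\le N}a_nn^{-it}\Big|\,dt
\ge \sqrt N\,e^{-C(\log\log\log N)^2}.
\]
Thus no choice of phases saves a power of $\log N$ over square-root cancellation. We also prove that the coefficients $a_n=1$ maximize every moment of real order greater than $2$, up to a constant, and we find the threshold in a problem of Saksman and Seip on homogeneous Dirichlet polynomials.
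\end{abstract}
\maketitle

\section{Introduction}

Let $g(z)=\sum_{n\le N}a_nz^n$ be a polynomial with $|a_n|=1$. Then
\begin{equation}\label{eq:classical}
\|g\|_{L^1(\TT)}\gtrsim\log N,\qquad \|g\|_{L^{2q}(\TT)}\le N^{1-1/(2q)},\quad q\ge1,
\end{equation}
and the Dirichlet kernel attains both bounds, up to constants. The first is the simplest case of Littlewood's conjecture \cite{Konyagin,MPS}, and follows from Hardy's inequality. The second follows by interpolating between $L^2$ and $L^\infty$.

For Dirichlet polynomials $f(s)=\sum_{n\le N}a_nn^{-s}$, normed by
\[
\|f\|_{\HH^{2q}}^{2q}=\lim_{T\to\infty}\frac1{2T}\int_{-T}^T|f(it)|^{2q}\,dt,\qquad q>0,
\]
even the case $a_n=1$ is difficult. Confirming a conjecture of Helson, Harper \cite{HarperI,HarperII} proved that
\begin{equation}\label{eq:harper}
\Big\|\sum_{n\le N}n^{-s}\Big\|_{\HH^{2q}}\asymp_q
\begin{cases}
\sqrt N\,(\log\log N)^{-1/4},&0<q<1,\\
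\sqrt N\,(\log N)^{(q-1)^2/(2q)},&q\ge1.
\end{cases}
\end{equation}
The counterpart of Littlewood's problem is to decide how much more cancellation other unimodular coefficients can produce; see Xu \cite{Xu} for a discussion of general weights. In particular, can one have
\begin{equation}\label{eq:question}
\|f\|_{\HH^1}\le\sqrt N(\log N)^{-c}
\end{equation}
for a fixed $c>0$ and arbitrarily large $N$?

Some restrictions on $c$ are known. Helson's inequality \cite{Helson} gives $c\le1/4$. The argument of Bondarenko and Seip \cite{BS}, based on fourth moments of homogeneous parts, gives $c\le0.05616$. A fourth moment argument loses a fixed power of $\log N$, for the same reason that the multiplication table is sparse \cite{Ford}. The much better lower bounds of Harper, Nikeghbali and Radziwi\l\l\ \cite{HNR} and of Harper \cite{HarperI} rest on Euler products, which general coefficients do not have.

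Our main result answers \eqref{eq:question} in the negative. To state it, we regard $z=(z_p)\in\TT^\infty$, indexed by the primes, as a completely multiplicative function, and let
\[
F(z)=\sum_{n\le N}a_nz(n)
\]
be the Bohr lift of $f$. If $m$ is the Haar probability measure on $\TT^\infty$, then $\|f\|_{\HH^{2q}}=\|F\|_{L^{2q}(m)}$. In probabilistic terms, $z(n)$ is a Steinhaus random multiplicative function.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $N$ be sufficiently large, and put $\Lambda=\exp(C(\log\log\log N)^2)$. If $|a_n|=1$ for all $n\le N$, then
\[
m\big(\{|F|\ge\sqrt N/\Lambda\}\big)\ge1/\Lambda.
\]
Consequently, $\|f\|_{\HH^{2q}}\ge\sqrt N\,\Lambda^{-1-1/(2q)}$ for every $q>0$.
\end{theorem}

The last step of the proof adapts an idea from Perfekt's Fej\'er--Riesz inequality \cite{Perfekt}: a test function keeps its reproducing property when it is cut down to a rotation invariant set, and this set may be chosen to suit $f$. The main work is to show that one homogeneous part of $F$ is not concentrated on a small set. Since $F$ has no product structure, we do this by estimating the singular values of matrices formed from its derivatives.

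The same estimates give the exact analogue of the second inequality in \eqref{eq:classical}.

\begin{theorem}\label{thm:majorant}
Let $q>1$ and $N\ge3$. If $|a_n|\le1$ for all $n\le N$, then
\[
\|f\|_{\HH^{2q}}\lesssim_q\sqrt N\,(\log N)^{(q-1)^2/(2q)}.
\]
\end{theorem}

By \eqref{eq:harper}, this says that the frequencies $\{\log n:n\le N\}$ have the Hardy--Littlewood majorant property. That property is automatic for integer $q$, but for general sets of frequencies it fails at other exponents \cite{GR}. When $1<q<2$, interpolation between integer values of $q$ gives only $q-1$ in place of $(q-1)^2$. Applying H\"older's inequality with the exponents $2q<2<2+2\varepsilon$, we obtain a lower bound which covers every set of positive density.

\begin{corollary}
Let $0<q<1$ and $\delta,\varepsilon>0$. If $|a_n|\le1$ and $\sum_{n\le N}|a_n|^2\ge\delta N$, then
$\|f\|_{\HH^{2q}}^{2q}\gtrsim_{q,\delta,\varepsilon}N^q(\log N)^{-\varepsilon}$.
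\end{corollary}

Next, let $\Omega(n)$ count the prime factors of $n$ with multiplicity. Saksman and Seip \cite[Problem~4.2]{SS} asked for which degrees $h$ the $\HH^{2q}$-norm and the $\HH^2$-norm of
\begin{equation}\label{eq:homog}
f(s)=\sum_{n\le N,\ \Omega(n)=h}a_nn^{-s}
\end{equation}
are comparable, when $a_n=1$ and $q$ is an integer. For $q=2$, the threshold is $\frac12\log\log N$ \cite{BS}. We find it for every real $q>1$.

\begin{theorem}\label{thm:homog}
Let $q>1$ and $\delta>0$, and let $f$ be given by \eqref{eq:homog}, with $|a_n|=1$. If $1\le h\le(1/q-\delta)\log\log N$, then
\[
\|f\|_{\HH^{2q}}\lesssim_{q,\delta}\|f\|_{\HH^2}.
\]
If $h/\log\log N\to\beta\in(1/q,2)$ and $a_n=1$, then $\|f\|_{\HH^{2q}}/\|f\|_{\HH^2}\to\infty$.
\end{theorem}

Theorem~\ref{thm:main} falls short of the bound
\[
\|f\|_{\HH^1}\gtrsim\sqrt N(\log\log N)^{-1/4}
\]
suggested by \eqref{eq:harper}: our exponent of $\log\log N$ is $O(\log\log\log N)$ rather than $1/4$. We do not know whether this sharper bound holds for all unimodular coefficients.

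\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We shall isolate one homogeneous part of $F$, show that it is not concentrated on a small set, and transfer this information to $F$. Throughout, $a_n=0$ for $n>N$, the letters $p$ and $R$ denote primes, and
\[
\ell=\log\log N,\qquad\lambda=\log\ell.
\]

We begin with the transfer. Suppose that the primes up to $N$ have been partitioned into blocks $\mathcal P_i$. The \emph{type} of $n$ is the vector $\xi=(\xi_i)$, where $\xi_i$ is the number of prime factors of $n$ in $\mathcal P_i$, counted with multiplicity. Let $F_\xi$ be the sum of the terms of $F$ of type $\xi$. Given numbers $w_i\in\TT$, let $w\cdot z$ be obtained by multiplying $z_p$ by $w_i$ for $p\in\mathcal P_i$. Then
\[
F_\xi(w\cdot z)=w^\xi F_\xi(z).
\]
We call a set \emph{invariant} if it is preserved by all these rotations.

\begin{lemma}\label{lem:local}
Let $\omega$ be a type, and let $D$ be a measurable invariant set on which $F_\omega\ne0$. Put $\psi=\ind_DF_\omega/|F_\omega|$. Then
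\[
\int F\overline\psi\,dm=\int_D|F_\omega|\,dm.
\]
In particular, $\int_D|F|\,dm\ge\int_D|F_\omega|\,dm$.
\end{lemma}

\begin{proof}
Invariance gives $\psi(w\cdot z)=w^\omega\psi(z)$. The substitution $z\mapsto w\cdot z$ preserves $m$ and multiplies $F_\xi\overline\psi$ by $w^{\xi-\omega}$. Hence $\int F_\xi\overline\psi\,dm=0$ for $\xi\ne\omega$.
\end{proof}

\begin{remark}
This is the averaging argument of \cite[Lemma~2.1]{Perfekt}, where it is applied to one block and to degree zero, after a M\"obius change of variables. Without the cutoff it gives the contractivity of homogeneous projections, used in \cite{BS}. The cutoff lets us discard the large values of $F$, and so obtain a distributional estimate.
\end{remark}

We next need three general estimates. Write $\|A\|_{S_t}$ for the Schatten norm of a matrix, so that $\|A\|_{S_\infty}$ is its operator norm. For a matrix-valued function $\Psi$, put
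\[
\|\Psi\|_{2q}=\Big(\int\|\Psi(z)\|_{S_{2q}}^{2q}\,dm(z)\Big)^{1/(2q)}.
\]
The first estimate is an analytic counterpart of the smoothness inequality of Ball, Carlen and Lieb \cite{BCL}. Their constant is $2q-1$. It is essential here to have the constant $q$, as in Weissler's scalar inequality \cite{Weissler}. The passage to several variables follows \cite{Bayart,BRW}.

\begin{lemma}\label{lem:matrix}
Let $q\ge1$, and let $\Psi(z)=\sum_bA_bz(b)$ be a matrix-valued polynomial in the variables $z_p$, $p\le y$.
\begin{enumerate}
\item[(a)] If only squarefree $b$ occur, then
\[
\|\Psi\|_{2q}^2\le\sum_bq^{\Omega(b)}\|A_b\|_{S_{2q}}^2.
\]
\item[(b)] If $\|A_b\|_{S_{2q}}\le H\rho(b)$, where $\rho$ is completely multiplicative and $0\le\rho(p)<1$, then
\[
\|\Psi\|_{2q}^2\le H^2\prod_{p\le y}\Big(1+\frac{q\rho(p)^2}{(1-\rho(p))^4}\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that a matrix polynomial $Y(\zeta)=\sum_\nu Y_\nu\zeta^\nu$ in one variable satisfies
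\begin{equation}\label{eq:onevar}
\|Y\|_{2q}^2\le\|Y_0\|_{S_{2q}}^2+qL^2,\qquad L=\sum_{\nu\ge1}\nu\|Y_\nu\|_{S_{2q}}.
\end{equation}
We may assume that the matrices are square. For $\eta>0$, consider the smooth function $\phi=\tr(YY^*+\eta)^q$. Fix $|\zeta|\le1$. After multiplying by constant unitary matrices, $Y(\zeta)$ is diagonal with entries $s_i\ge0$. Put $t_i=s_i^2+\eta$ and $B=Y'(\zeta)$. The usual formula for the second derivative of a trace function gives
\[
\partial\bar\partial\phi(\zeta)
=q\sum_{i,j}\Big(t_i^{q-1}+s_j^2\,\frac{t_i^{q-1}-t_j^{q-1}}{t_i-t_j}\Big)|B_{ij}|^2,
\]
where difference quotients are read as derivatives when $t_i=t_j$. In particular, $\phi$ is subharmonic. Put $\theta=1-1/q$ and $u_{ij}=(t_i^q+t_j^q)/2$. Since $s_j^2\le t_j$, the expression in parentheses is at most
\[
\frac{t_i^q-t_j^q}{t_i-t_j}=q\int_0^1(xt_i+(1-x)t_j)^{q-1}\,dx\le q\,u_{ij}^\theta,
\]
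by H\"older's inequality and the convexity of $t^q$.

Consider the analytic family of maps $B\mapsto(u_{ij}^{\sigma/2}B_{ij})$. For $\Re\sigma=0$, they are isometries of $S_2$. For $\Re\sigma=1$, they map $S_\infty$ to $S_2$ with norm at most $\phi(\zeta)^{1/2}$, because every row and column of $B$ has length at most $\|B\|_{S_\infty}$. As $[S_2,S_\infty]_\theta=S_{2q}$, complex interpolation yields
\[
\sum_{i,j}u_{ij}^\theta|B_{ij}|^2\le\phi(\zeta)^\theta\|B\|_{S_{2q}}^2.
\]
Therefore $\partial\bar\partial\phi\le q^2L^2\phi^\theta$ in the unit disc.

Let $U(t)$ be the mean of $\phi$ on the circle $|\zeta|^2=t$. By Jensen's inequality, $(tU')'\le q^2L^2U^\theta$. Since $U$ is nondecreasing, integration gives $U'\le q^2L^2U^\theta$, that is, $(U^{1/q})'\le qL^2$. We integrate over $[0,1]$ and let $\eta\to0$ to obtain \eqref{eq:onevar}.

Now single out one variable and write $\Psi=\sum_\nu z_p^\nu\Psi_\nu$. Applying \eqref{eq:onevar} in $z_p$ and Minkowski's inequality in the other variables, we get
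\[
\|\Psi\|_{2q}^2\le\|\Psi_0\|_{2q}^2+q\Big(\sum_{\nu\ge1}\nu\|\Psi_\nu\|_{2q}\Big)^2.
\]
Both statements follow by induction on the number of variables.
\end{proof}

We group the primes by size. Let
\[
y_k=\exp(e^k),\quad k\ge-1,\qquad I_k=\{p:y_{k-1}<p\le y_k\},\quad k\ge0.
\]
Note that $y_{-1}<2$. The estimates of Chebyshev and Mertens give, for $t>0$ and $0\le\alpha\le e^{-k}/10$,
\begin{equation}\label{eq:primes}
\#\{p\in I_k:p\le t\}\lesssim e^{-k}\min(t,y_k),\qquad
\sum_{p\le y_k}p^{-1+\alpha}=k+O(1).
\end{equation}
The second estimate exploits the restriction $n\le N$. It shows that a matrix supported under a hyperbola has small operator norm, whatever the phases of its entries.

\begin{lemma}\label{lem:arith}
Let $0\le\alpha\le e^{-k}/10$. Let $A$ be a matrix with rows indexed by $p\in I_k$, and suppose that its columns $c$ carry positive numbers $t_c$ and $w_c$ such that
\[
|A_{pc}|\le w_c\ind_{pt_c\le x},\qquad\sum_{t_c\le t}w_c^2\le Bt^{1-\alpha}\quad(t>0).
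\]
Then, uniformly for $q\ge1$,
\[
\|A\|_{S_{2q}}^2\lesssim Bx^{1-\alpha}e^{-k(1-1/q)}.
\]
\end{lemma}

\begin{proof}
Since $p^\alpha\le2$ on $I_k$, we have
\[
|(AA^*)_{pp'}|\le\frac{2Bx^{1-\alpha}}{\max(p,p')}.
\]
Taking the trace gives $\|A\|_{S_2}^2\lesssim Bx^{1-\alpha}$. Summing \eqref{eq:primes} over dyadic intervals, we also have
\[
\sum_{p'\in I_k}\frac{(p')^{-1/2}}{\max(p,p')}\lesssim e^{-k}p^{-1/2}.
\]
Schur's test therefore gives $\|A\|_{S_\infty}^2\lesssim e^{-k}Bx^{1-\alpha}$. It remains to use the inequality $\|A\|_{S_{2q}}\le\|A\|_{S_2}^{1/q}\|A\|_{S_\infty}^{1-1/q}$.
\end{proof}

The third estimate explains the role of the matrices. Let $X(z)=\sum_nv_nz(n)$ be a polynomial in the variables $z_p$, $p\le y_K$, with coefficients in a finite-dimensional Hilbert space. For $-1\le k\le K$, factor $n=br$, where the prime factors of $b$ are at most $y_k$ and those of $r$ lie in $(y_k,y_K]$. Form the vector
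\[
X_k(z)=\Big(\sum_bv_{br}z(b)\Big)_r.
\]
For $k\ge0$, let $\Psi_k$ be the matrix with rows $\partial X_k/\partial z_p$, $p\in I_k$. If $\nu_p(n)$ is the exponent of $p$ in $n$, then
\begin{equation}\label{eq:psi}
\Psi_k(z)=\sum_bA_bz(b),\qquad\text{where row $p$ of $A_b$ is }\big(\nu_p(bp)\,v_{bpr}\big)_r.
\end{equation}

We use the following Poincar\'e inequality. For $2\le t<\infty$ and Lipschitz functions $u$ on $\TT^d$,
\begin{equation}\label{eq:poincare}
\Big\|u-\int u\,dm\Big\|_{L^t}\le C_t\big\||\nabla u|\big\|_{L^t},
\end{equation}
where $C_t$ is independent of $d$. For Gaussian measure this is \cite[Theorem~2.2]{Pisier}. It transfers to $\TT^d$ by applying in each coordinate the Lipschitz map $x\mapsto e^{2\pi i\Phi(x)}$, where $\Phi$ is the normal distribution function.

\begin{lemma}\label{lem:scales}
There are functions $\eta_k\ge0$ such that
\[
|X(z)|\le\|X\|_{L^2}+\sum_{k=0}^K\eta_k(z),
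\]
and $\|\eta_k\|_{L^t}\le C_t\|\Psi_k\|_{2q}$ whenever $2\le t\le2q$.
\end{lemma}

\begin{proof}
Let $E_k$ denote integration in the variables $z_p$, $p\in I_k$. Orthogonality gives $E_k|X_k|^2=|X_{k-1}|^2$, so that $E_k|X_k|\le|X_{k-1}|$. Hence
\[
|X_k|\le|X_{k-1}|+\eta_k,\qquad\eta_k:=\big||X_k|-E_k|X_k|\big|.
\]
The first assertion follows, since $|X_{-1}|=\|X\|_{L^2}$ and $X_K=X$.

The derivative of $X_k$ along a real unit vector $(c_p)_{p\in I_k}$ in the angular variables is $\sum_pic_pz_p\,\partial X_k/\partial z_p$, which has length at most $\|\Psi_k\|_{S_\infty}$. The gradient of $|X_k|$ in these variables obeys the same bound almost everywhere. Apply \eqref{eq:poincare}, and integrate in the other variables.
\end{proof}

We now choose the blocks and the type $\omega$. From here to the end of the section, $|a_n|=1$ for $n\le N$, and $N$ is large. Put $K=\lfloor\ell-2\lambda\rfloor$. By repeatedly halving and rounding down, we find integers $k_0<\dots<k_J=K$ with
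\[
400\lambda\le k_0\le900\lambda,\qquad2\le k_i/k_{i-1}\le3,\qquad J=O(\lambda).
\]
Let $\mathcal P_0,\dots,\mathcal P_{J+2}$ consist of the primes in the successive intervals
\[
(1,y_{k_0}],\ (y_{k_0},y_{k_1}],\ \dots,\ (y_{k_{J-1}},y_K],\ (y_K,\sqrt N],\ (\sqrt N,N].
\]
Put $\mu_i=\sum_{p\in\mathcal P_i}1/p$, and let
\[
\omega=(0,\omega_1,\dots,\omega_J,0,1),\qquad
\omega_i=\big\lfloor\mu_i-6\sqrt{\lambda k_i}\big\rfloor,\quad1\le i\le J.
\]
For $0\le i\le J$ we have $\mu_i\ge k_i/3$ and $6\sqrt{\lambda k_i}\le3k_i/10$. Thus $\omega_1,\dots,\omega_J$ are positive, and
\begin{equation}\label{eq:deficit}
\omega_i\le\mu_i-6\sqrt{\lambda k_i},\qquad0\le i\le J.
\end{equation}
Integers of type $\omega$ have slightly too few prime factors at every scale. Barriers of this kind appear in \cite{Ford}, and the use of one large prime is as in \cite{HNR,HarperI}.

\begin{lemma}\label{lem:flat}
Let $V=\|F_\omega\|_{L^2}$. Then $V^2\ge Ne^{-O(\lambda^2)}$ and $\|F_\omega\|_{L^1}\ge\frac23V$.
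\end{lemma}

\begin{proof}
Let $\mathcal M$ be the set of squarefree integers of type $(0,\omega_1,\dots,\omega_J,0,0)$. Each $n\in\mathcal M$ satisfies $n\le y_K^\ell\le N^{1/4}$. The squarefree part of $F_\omega$ is
\[
G=\sum_{R\in\mathcal P_{J+2}}z_RG_R,\qquad G_R=\sum_{n\in\mathcal M}a_{nR}z(n).
\]
Put $Z=\prod_{i=1}^J\mu_i^{\omega_i}/\omega_i!$. Draw $\omega_i$ primes independently from each $\mathcal P_i$, $1\le i\le J$, with probabilities $1/(p\mu_i)$. The probability of no repetition is $Z^{-1}\sum_{n\in\mathcal M}1/n$. Since $\omega_i\le\mu_i$, it is at least $1-\sum_{p>y_{k_0}}p^{-2}\ge1/2$. Hence
\begin{equation}\label{eq:Gnorm}
\|G\|_{L^2}^2=\sum_{n\in\mathcal M}\big(\pi(N/n)-\pi(\sqrt N)\big)\asymp\frac{NZ}{\log N}.
\end{equation}
Stirling's formula and the inequality $\log(\mu_i/\omega_i)\ge1-\omega_i/\mu_i$ give
\[
\frac{\mu_i^{\omega_i}}{\omega_i!}\ge\frac1{e\sqrt{\omega_i}}\exp\Big(\mu_i-\frac{(\mu_i-\omega_i)^2}{\mu_i}\Big)\ge e^{\mu_i-O(\lambda)}.
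\]
As $\mu_1+\dots+\mu_J=\ell-O(\lambda)$, it follows that $V^2\ge\|G\|_{L^2}^2\ge Ne^{-O(\lambda^2)}$. Moreover, $y_{k_0}\ge\exp(\ell^{400})$, so
\begin{equation}\label{eq:sqfree}
\|F_\omega-G\|_{L^2}^2\le N\sum_{p>y_{k_0}}p^{-2}=o(V^2).
\end{equation}

We apply Lemma~\ref{lem:scales} to the vector $X=(G_R)_R$. Then $\Psi_k=0$ for $k\le k_0$. Let $k_{i-1}<k\le k_i$, and define $\mathcal M'$ like $\mathcal M$, with $\omega_i$ replaced by $\omega_i-1$. In \eqref{eq:psi}, the column $(r,R)$ of $A_b$ vanishes unless $br\in\mathcal M'$, and its entry in row $p$ is bounded by $\ind_{prR\le N/b}$. Since $R>\sqrt N$, the number of such columns with $rR\le t$ is
\[
\lesssim\frac t{\log N}\sum_{r:\,br\in\mathcal M'}\frac1r.
\]
Take $q=1+\varepsilon$, where $\varepsilon=\sqrt{\lambda/k_{i-1}}\le1$. Lemma~\ref{lem:arith} with $\alpha=0$ and Lemma~\ref{lem:matrix}(a) give
\begin{equation}\label{eq:psibound}
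\|\Psi_k\|_{2q}^2\lesssim e^{-k(\varepsilon-\varepsilon^2)}\frac N{\log N}\sum_{br\in\mathcal M'}\frac{q^{\Omega(b)}}{br}.
\end{equation}

The last sum factors over the blocks. Let $s$ be the sum of $1/p$ over those $p\in\mathcal P_i$ with $p\le y_k$. The factor from $\mathcal P_i$ is at most
\[
\frac{(\mu_i+\varepsilon s)^{\omega_i-1}}{(\omega_i-1)!}\le e^{\varepsilon s}\frac{\mu_i^{\omega_i}}{\omega_i!},
\]
because $\omega_i\le\mu_i$. The factor from $\mathcal P_j$ is at most $e^{\varepsilon\omega_j}\mu_j^{\omega_j}/\omega_j!$ if $j<i$, and at most $\mu_j^{\omega_j}/\omega_j!$ if $j>i$. By \eqref{eq:primes} and \eqref{eq:deficit},
\[
s+\sum_{j<i}\omega_j\le k-6\sqrt{\lambda k_{i-1}}+O(1).
\]
We insert these bounds in \eqref{eq:psibound}. Using \eqref{eq:Gnorm} and $k\le3k_{i-1}$, we find that
\[
\|\Psi_k\|_{2q}^2\lesssim\exp\big(\varepsilon^2k-6\varepsilon\sqrt{\lambda k_{i-1}}\big)\|G\|_{L^2}^2\le\ell^{-3}\|G\|_{L^2}^2.
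\]

There are at most $\ell$ values of $k$. Lemma~\ref{lem:scales}, with $t=2$, therefore gives $|X|\le\|G\|_{L^2}+\eta$, where $\|\eta\|_{L^2}\lesssim\ell^{-1/2}\|G\|_{L^2}$. Multiplying by $|X|$ and integrating, we obtain
\[
\|X\|_{L^1}\ge\|G\|_{L^2}-\|\eta\|_{L^2}=(1-o(1))V.
\]
Khintchine's inequality in the variables $z_R$ gives $\|G\|_{L^1}\ge2^{-1/2}\|X\|_{L^1}$. Since $2^{-1/2}>2/3$, the lemma follows from \eqref{eq:sqfree}.
\end{proof}

We can now specify the set to be used in Lemma~\ref{lem:local}.

\begin{definition}
Let $W=\sum_\xi\|F_\xi\|_{L^2}$, and let $D$ be the set of $z$ such that
\[
|F_\omega(z)|\ge V/6\quad\text{and}\quad\sum_\xi|F_\xi(z)|\le8W.
\]
\end{definition}

Both conditions involve only the moduli $|F_\xi|$, so $D$ is invariant.

\begin{lemma}\label{lem:D}
We have $m(D)\ge1/8$ and $W\le\sqrt Ne^{O(\lambda^2)}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:flat} and the Cauchy--Schwarz inequality,
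\[
\tfrac23V\le\tfrac16V+V\,m(\{|F_\omega|\ge V/6\})^{1/2}.
\]
Thus the first condition holds on a set of measure at least $1/4$. By Markov's inequality, the second fails on a set of measure at most $1/8$.

Put $x=1+1/\ell$. We have $x^{\Omega(n)}=\sum_{d\mid n}g(d)$, where $g$ is multiplicative and $g(p^\nu)=x^{\nu-1}(x-1)$. Hence
\[
\sum_{n\le N}x^{\Omega(n)}\le N\prod_{p\le N}\Big(1+\frac{x-1}{p-x}\Big)\lesssim N.
\]
Writing $|\xi|=\sum_i\xi_i$, we conclude that
\[
W^2\le\sum_\xi x^{-|\xi|}\sum_{n\le N}x^{\Omega(n)}\lesssim(\ell+1)^{J+3}N.\qedhere
\]
\end{proof}

To complete the proof of Theorem~\ref{thm:main}, let $E=\{|F|\ge V/12\}$. Since $|F|\le8W$ on $D$, Lemma~\ref{lem:local} gives
\[
\frac V6\,m(D)\le\int_D|F|\,dm\le\frac V{12}\,m(D)+8W\,m(E).
\]
By Lemmas~\ref{lem:flat} and~\ref{lem:D}, we have $V\ge\sqrt Ne^{-O(\lambda^2)}$ and
\[
m(E)\ge\frac V{768W}\ge e^{-O(\lambda^2)}.
\]
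This is the distributional estimate, and the norm estimate follows by integrating over $E$. \qed

\section{Proofs of Theorems~\ref{thm:majorant} and~\ref{thm:homog}}

We prove the two upper bounds together, allowing constants to depend on $q$, and also on $\delta$ in Theorem~\ref{thm:homog}. The estimates proceed one scale at a time, like the moment estimates for multiplicative cascades in \cite{KP}. Put $\beta=1$ in the setting of Theorem~\ref{thm:majorant}, and $\beta=h/\ell$ in that of Theorem~\ref{thm:homog}.

For $0\le j<\ell+1$, let $F^{(j)}$ consist of the terms of $F$ whose largest prime factor lies in $I_j$. Its mean in the variables $z_R$, $R\in I_j$, is zero. Thus \eqref{eq:poincare} gives
\begin{equation}\label{eq:gradient}
\|F^{(j)}\|_{L^{2q}}\lesssim\|X\|_{L^{2q}},\qquad X=\big(\partial F^{(j)}/\partial z_R\big)_{R\in I_j}.
\end{equation}
We apply Lemma~\ref{lem:scales} to $X$, with $K=j$ and $v_n=(\nu_R(nR)a_{nR})_{R\in I_j}$.

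Let $\Omega_k(n)$ count the prime factors of $n$ in $I_k$, with multiplicity, and put
\[
\gamma=11/10,\qquad\alpha=e^{-j}/10.
\]
In \eqref{eq:psi}, the entry of $A_b$ in row $p$ and column $(r,R)$ has modulus
\begin{equation}\label{eq:entries}
\nu_p(bp)\,\nu_R(bprR)\,|a_{bprR}|\lesssim\gamma^{\Omega_k(b)}\gamma^{\Omega_j(r)}\ind_{prR\le N/b}.
\end{equation}
In the homogeneous case, it vanishes unless $\Omega(r)=h-2-\Omega(b)$.

We count the columns. By \eqref{eq:primes}, there are $O(e^{-j}t^{1-\alpha})$ primes $R\le t$ in $I_j$. For $-1\le k\le j$ and $|\zeta|\le1$, summing over all $r$ with prime factors in $(y_k,y_j]$, we have
\begin{equation}\label{eq:euler}
\Big|\sum_r\frac{\zeta^{\Omega(r)}\gamma^{2\Omega_j(r)}}{r^{1-\alpha}}\Big|
=\prod_{y_k<p\le y_j}\Big|1-\frac{\zeta\gamma^{2\Omega_j(p)}}{p^{1-\alpha}}\Big|^{-1}
\lesssim e^{(j-k)\Re\zeta}.
\end{equation}
Here we used \eqref{eq:primes} and $\gamma^2p^{-1+\alpha}<2/3$. Cauchy's formula on $|\zeta|=\beta$ now gives
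\begin{equation}\label{eq:cauchy}
\sum_{\Omega(r)=i}\frac{\gamma^{2\Omega_j(r)}}{r^{1-\alpha}}\lesssim\frac{\beta^{-i}e^{\beta(j-k)}}{\sqrt{1+\beta(j-k)}}.
\end{equation}
We use \eqref{eq:euler} with $\zeta=1$ for Theorem~\ref{thm:majorant}, and \eqref{eq:cauchy} for Theorem~\ref{thm:homog}. In both cases, the sum of $\gamma^{2\Omega_j(r)}$ over the nonzero columns of $A_b$ with $rR\le t$ is $O(B_{jk}\beta^{\Omega(b)}t^{1-\alpha})$, where, respectively,
\[
B_{jk}=e^{-k}\qquad\text{and}\qquad B_{jk}=\frac{e^{-j}\beta^{1-h}e^{\beta(j-k)}}{\sqrt{1+\beta(j-k)}}.
\]
The same count with $k=-1$, and with $\Omega(r)=h-1$ in the homogeneous case, shows that $\|X\|_{L^2}^2\lesssim B_{j,-1}N^{1-\alpha}$.

By \eqref{eq:entries} and Lemma~\ref{lem:arith},
\[
\|A_b\|_{S_{2q}}^2\lesssim B_{jk}N^{1-\alpha}e^{-k(1-1/q)}\rho(b)^2,\qquad
\rho(b)^2=\frac{\beta^{\Omega(b)}\gamma^{2\Omega_k(b)}}{b^{1-\alpha}}.
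\]
For $p\le y_k$ we have $\rho(p)^2<2/3$ and $\rho(p)^2\lesssim1/p$, while $\sum_{p\le y_k}\rho(p)^2=\beta k+O(1)$. The product in Lemma~\ref{lem:matrix}(b) is therefore $O(e^{q\beta k})$. Lemma~\ref{lem:scales}, with $t=2q$, and \eqref{eq:gradient} give
\begin{equation}\label{eq:master}
\|F^{(j)}\|_{L^{2q}}\lesssim\sum_{k=-1}^j\Big(B_{jk}N^{1-\alpha}e^{k(q\beta-1+1/q)}\Big)^{1/2}.
\end{equation}

In the setting of Theorem~\ref{thm:majorant}, the $k$th term is at most $\sqrt N\,e^{k(q-1)^2/(2q)}$. Summing over $k\le j<\ell+1$ and adding the constant term of $F$ proves that theorem.

For Theorem~\ref{thm:homog}, note that $N^{-\alpha}=\exp(-e^{\ell-j}/10)$ and that
\[
h=\beta\ell\le(1+\beta(j-k))(1+|\ell-j|)(1+|k|).
\]
The square of the $k$th term in \eqref{eq:master} is therefore bounded by a constant times
\[
\frac{Ne^{h-\ell}\beta^{1-h}}{\sqrt h}\cdot e^{2|\ell-j|}\exp(-e^{\ell-j}/10)\cdot(1+|k|)e^{-(q-1)\delta k}.
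\]
The square roots of the last two factors have bounded sums over $j<\ell+1$ and $k\ge-1$. By Stirling's formula,
\begin{equation}\label{eq:homogbound}
\|F\|_{L^{2q}}^2\lesssim\frac N{\log N}\frac{\ell^{h-1}}{(h-1)!}.
\end{equation}
Let $\pi_h(N)$ be the number of $n\le N$ with $\Omega(n)=h$. The Sathe--Selberg theorem \cite[Theorem~7.19]{MV} states that
\begin{equation}\label{eq:sathe}
\pi_h(N)=\Big(\kappa\Big(\frac{h-1}\ell\Big)+o(1)\Big)\frac N{\log N}\frac{\ell^{h-1}}{(h-1)!},
\end{equation}
uniformly for $1\le h\le(2-\delta)\ell$, where $\kappa$ is continuous and positive on $[0,2)$. Since $\|F\|_{L^2}^2=\pi_h(N)$, the first assertion of Theorem~\ref{thm:homog} follows from \eqref{eq:homogbound}.

Finally, suppose that $a_n=1$ and $h/\ell\to\beta\in(1/q,2)$. Constants may now depend on $\beta$. Fix $k\ge1$, and write $F/\|F\|_{L^2}=\sum_bz(b)U_b$, where $b$ has no prime factor above $y_k$ and $U_b$ depends only on the variables $z_p$, $p>y_k$. Integrating $|F|^2/\|F\|_{L^2}^2$ in those variables gives
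\[
M_N(z)=\sum_{b,b'}\langle U_b,U_{b'}\rangle z(b)\overline{z(b')}.
\]
By \eqref{eq:sathe}, $\pi_{h-i}(N/d)/\pi_h(N)\to\beta^i/d$ for fixed $i$ and $d$. Inclusion--exclusion over the primes up to $y_k$ then yields
\[
\langle U_b,U_{b'}\rangle\to\ind_{\Omega(b)=\Omega(b')}\frac{\beta^{\Omega(b)}}{\max(b,b')}\prod_{p\le y_k}\Big(1-\frac\beta p\Big).
\]
The diagonal terms sum to $1$, both before and after passing to the limit. The tails of $\sum_b\|U_b\|_{L^2}^2$ are thus uniformly small for large $N$, and $M_N$ converges in $L^1$ to its termwise limit. This limit is
\[
M(z)=\int_{\mathbb R}\int_{-\pi}^\pi P\big((e^{i\vartheta}p^{i\tau}z_p)_p\big)\frac{d\vartheta}{2\pi}\,\frac{d\tau}{2\pi(1/4+\tau^2)},
\]
as one sees by expanding the Poisson kernel
\[
P(z)=\prod_{p\le y_k}\frac{1-\beta/p}{|1-\sqrt{\beta/p}\,z_p|^2}.
\]
Jensen's inequality and Fatou's lemma give
\begin{equation}\label{eq:fatou}
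\liminf_{N\to\infty}\frac{\|F\|_{L^{2q}}^{2q}}{\|F\|_{L^2}^{2q}}\ge\int M^q\,dm.
\end{equation}

Let $Q$ be the average of the above translates of $P$ over $|\vartheta|\le1/k$ and $0\le\tau\le e^{-k}$. Then $M$ dominates a constant times $k^{-1}e^{-k}$ times a sum of $\lfloor e^k\rfloor$ translates of $Q$. Since $q>1$,
\[
\int M^q\,dm\gtrsim k^{-q}e^{-(q-1)k}\int Q^q\,dm.
\]
Let $c_p$ and $c_p'$ be the averages of $e^{i\vartheta}p^{i\tau}$ and of its square over the same rectangle. Bounding the arithmetic mean below by the geometric mean, we get
\[
\log Q(z)\ge\sum_{p\le y_k}\Big(2\sqrt{\beta/p}\,\Re(c_pz_p)+\frac\beta p\big(\Re(c_p'z_p^2)-1\big)\Big)-O(1).
\]
As $|c_p-1|\le1/k+e^{-k}\log p$, integration in each variable gives
\[
\int Q^q\,dm\gtrsim\exp\Big(\sum_{p\le y_k}\frac\beta p\big(q^2|c_p|^2-q\big)\Big)\gtrsim e^{\beta q(q-1)k}.
\]
The right-hand side of \eqref{eq:fatou} is therefore at least a constant times $k^{-q}e^{(q-1)(\beta q-1)k}$. Since $\beta q>1$, letting $k\to\infty$ completes the proof. \qed

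\end{document}
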